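\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{prob}{Problem}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{example}{Example}[section]

\begin{document}

\title{Periods as volumes of divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\bf Abstract}
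\end{center}

Only countably many real numbers are volumes of Cartier divisors. We prove
that every nonnegative real period, in the sense of M. Kontsevich and
D. Zagier, is the volume of a Cartier divisor on a smooth complex projective
variety. In particular every nonnegative real algebraic number is a volume.
This settles a problem left open by C. Borntr\"ager and M. Nickel.

We also construct a divisor of volume $\frac{6}{5}\pi\coth\pi$ on a smooth
fourfold. Hence either some volume is not a period, or $e^{2\pi}$ is a
quotient of two periods.

\tableofcontents

\section*{Introduction}

The growth of the linear systems attached to a Cartier divisor $D$ on a
projective variety $X$ of dimension $n$ is measured by the {\em volume}
$$
\vol(D)=\lim_{m\to\infty}\frac{h^0(X,mD)}{m^n/n!}.
$$
Let $\cV\subset\R_{\ge 0}$ be the set of all such numbers, where $X$ runs over
the irreducible complex projective varieties. The volume of a nef divisor is
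an integer, and volumes on surfaces are rational by Zariski decomposition.
Other numbers appear in higher dimension:

\begin{itemize}
\item[(1)] A construction of S. D. Cutkosky gives quadratic irrational volumes
on $\bP^1$-bundles over abelian surfaces \cite{Cu}, \cite[2.3.B]{La}.

\item[(2)] A. K\"uronya, V. Lozovanu and C. Maclean proved that $\cV$ is a
countable multiplicative semigroup which contains transcendental numbers
\cite{KLM}.

\item[(3)] C. Borntr\"ager and M. Nickel proved that every totally real Galois
number field has a primitive element in $\cV$, and that $\pi\in\cV$ \cite{BN}.
\end{itemize}

These numbers are all {\em periods}. A real period is the value of an
absolutely convergent integral of a rational function over a subset of $\R^r$
given by polynomial inequalities, all coefficients being rational \cite{KZ}.
The relation between volumes and periods is raised in \cite{KLM}, and the
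first of the following questions is left open in \cite{BN}.

\begin{prob}
Which algebraic numbers are volumes? More generally, which periods are volumes?
\end{prob}

To our knowledge, (3) is the strongest earlier result. We show that the sign
is the only restriction.

\begin{main}
Every nonnegative real period is the volume of a Cartier divisor on a smooth
irreducible complex projective variety.
\end{main}

For instance $\sqrt[3]{2}$, $\zeta(3)$ and $\frac{22}{7}-\pi$ are volumes.

Chapter $1$ recalls the construction behind the examples (1)--(3). It produces
integrals of special polynomials over special convex sets. An arbitrary period
cannot be read off from it directly. Since $X$ is irreducible, it is not even
clear that such integrals can be added.

Addition is the subject of Chapter $2$. We place several deformations to the
normal cone over distinct points of $\bP^1$, and their contributions to the
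volume add up. The result is a set $\cT\subset\cV$ of explicit integrals which
is closed under addition. Moreover, a positive number belongs to $\cT$ as soon
as it belongs to $\cT+\Q$.

In Chapter $3$ we may therefore work modulo $\Q$. Integrating a derivative
gives a rational sum of elements of $\cT$, and this allows subtraction. By
subtraction we isolate one face of a convex body bounded by quadrics. The
projection of that face can be any bounded set defined by quadratic
inequalities, convex or not. Auxiliary variables and the Bernstein--Sato
functional equation then lead to all periods (Theorem~\ref{main_thm}).

Chapter $4$ concerns the converse. A surface with infinitely many Zariski
chambers yields a fourfold with a divisor of volume $\frac65\pi\coth\pi$
(Theorem~\ref{coth_thm}). We expect that this number is not a period, but we
do not prove it. Thus the Problem is solved, while the description of the
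whole set $\cV$ remains open.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The basics of volumes}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Prerequisites}

Varieties are projective over $\C$, irreducible, reduced and of positive
dimension. We write $a_+=\max(a,0)$ for $a\in\R$.

We use the following properties of the volume \cite[2.2.C, 11.4.7]{La}. The
limit which defines it exists. It extends to a continuous function on the real
N\'eron--Severi space $N^1(X)_\R$, homogeneous of degree $n=\dim X$ and
positive exactly on the big cone. It equals $D^n$ if $D$ is nef, it does not
decrease when an effective divisor is added, and it is preserved under pull
back by a birational morphism. By resolution of singularities, every element
of $\cV$ is realized on a smooth variety.

It is convenient to use the normalization
$$
v(D)=\vol(D)/n!.
$$
By the K\"unneth formula, homogeneity and continuity, real classes $D_1,D_2$ on
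two varieties satisfy
\begin{equation}\label{product}
v(D_1\boxtimes D_2)=v(D_1)\,v(D_2),
\end{equation}
where $D_1\boxtimes D_2$ is the sum of their pull backs to the product.

\subsection{Integrals of the volume function}

The two lemmas below are standard. We include proofs of the versions that we
need.

\begin{lem}\label{uniform}
Let $D_1,\ldots,D_r$ be Cartier divisors on a smooth variety $Y$ of dimension
$n$. For $a\in\Z^r$ set $D_a=\sum a_iD_i$ and $|a|=\sum|a_i|$. Then
$$
h^0(Y,D_a)=v(D_a)+o(|a|^n)\qquad\text{as }|a|\to\infty .
$$
\end{lem}

\begin{proof}
Write $D_i\sim H-H'$ with $H,H'$ smooth and very ample. By the restriction
sequences, $|h^0(D_a+D_i)-h^0(D_a)|$ is at most
$$
h^0(H,(D_a+H)|_H)+h^0(H',(D_a+H)|_{H'}).
$$
Choose $N$ such that all the divisors $N\pm D_j$ are base point free. Then
$|a|N-D_a$ is base point free, so the sum above does not decrease if $D_a$ is
replaced by $|a|N$. Therefore
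\begin{equation}\label{lipschitz}
h^0(D_a+D_i)-h^0(D_a)=O(|a|^{n-1}).
\end{equation}

Fix $0<\epsilon<1$. There is a finite set $S\subset\Z^r$ such that every
$a\in\Z^r$ with $|a|$ large lies within distance $\epsilon|a|$ of a vector $mb$,
with $b\in S$ and $m$ a positive integer. The lemma holds for the vectors $mb$,
by the definition of the volume. By (\ref{lipschitz}), $h^0(D_a)$ and
$h^0(D_{mb})$ differ by at most $C\epsilon|a|^n$, with $C$ independent of
$\epsilon$. By homogeneity and continuity, $v(D_a)$ and $v(D_{mb})$ differ by
at most $\eta(\epsilon)|a|^n$, where $\eta(\epsilon)\to0$ as $\epsilon\to0$.
Letting $\epsilon\to 0$ proves the lemma.
\end{proof}

\begin{lem}\label{bundle} (cf. \cite{Cu,KLM,BN})
Let $D_0,\ldots,D_r$ be Cartier divisors on a smooth variety $Y$, and set
$D(x)=D_0+\sum x_iD_i$ for $x\in\R^r$. There exist a $(\bP^1)^r$-bundle
$f:X\to Y$ and a Cartier divisor $A$ on $X$ such that
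$$
v(A-tf^*G)=\int_{[0,1]^r}v(D(x)-tG)\,dx
$$
for every Cartier divisor $G$ on $Y$ and every $t\in\R$.
\end{lem}

\begin{proof}
Let $X$ be the fiber product over $Y$ of the bundles
$\bP(\cO_Y\oplus\cO_Y(D_i))$, $1\le i\le r$, with tautological divisors $\xi_i$.
Set $A=f^*D_0+\sum\xi_i$. By continuity we may assume $t\in\Q$. If $m>0$ and
$mt$ are integers, then
$$
h^0(X,m(A-tf^*G))=\sum_{a\in\{0,\ldots,m\}^r}
h^0\Bigl(Y,mD_0+\sum a_iD_i-mtG\Bigr).
$$
Divide by $m^{\dim Y+r}$. By Lemma~\ref{uniform}, the right hand side becomes
a Riemann sum for the integral, up to an error which tends to $0$.
\end{proof}

\subsection{Powers of an elliptic curve}

Fix an elliptic curve $E$. For $u\in\Z^n$, let $\Theta_u$ be the pull back of
$\cO_E(0)$ by the homomorphism $E^n\to E$, $z\mapsto\sum u_iz_i$. Its first
Chern class is represented by
$$
\kappa\sqrt{-1}\sum_{i,j}u_iu_j\,dz_i\wedge d\bar z_j ,
$$
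where $\kappa>0$ is such that $\kappa\sqrt{-1}\,dz\wedge d\bar z$ has integral
$1$ on $E$. The matrices $uu^t$ generate the group of integral symmetric
matrices. Replacing $u_iu_j$ by the entries of a real symmetric matrix $M$, we
obtain a linear map $M\mapsto\Theta(M)\in N^1(E^n)_\R$ which sends integral
matrices to classes of Cartier divisors.

We have $\Theta(M)^n=n!\det M$, and $\Theta(M)$ is ample if and only if $M$ is
positive definite. Effective divisors on an abelian variety are nef, so big
classes are ample. Hence
\begin{equation}\label{det}
v(\Theta(M))=
\begin{cases}
\det M & \text{if $M$ is positive definite,}\\
0 & \text{otherwise.}
\end{cases}
\end{equation}

\begin{defn}
A {\em concave quadric} is a polynomial $\lambda\in\Q[x_1,\ldots,x_r]$ of degree
at most $2$ whose quadratic part is negative semidefinite.
\end{defn}

\begin{example}\label{quadric}
Let $\lambda$ be a concave quadric. Rational quadratic forms can be
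diagonalized over $\Q$, and positive rational numbers are sums of rational
squares. So we can write
$$
\lambda=\ell_0-\ell_1^2-\cdots-\ell_k^2
$$
with rational affine functions $\ell_i$. Let $\ell$ be the column with entries
$\ell_1,\ldots,\ell_k$. On $E^{k+1}$, let $G$ be the divisor where the first
coordinate vanishes, and set
$$
D(x)=\Theta\begin{pmatrix}\ell_0(x)&\ell(x)^t\\ \ell(x)&I_k\end{pmatrix}.
$$
This is an affine function of $x$ with rational classes as coefficients.
Subtracting $tG$ lowers the upper left entry by $t$, so (\ref{det}) gives
$$
v(D(x)-tG)=(\lambda(x)-t)_+ \qquad (x\in\R^r,\ t\in\R).
$$
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Sums of volumes}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The addition theorem}

For $s=1$, the count in the next proof is the usual computation of the weight
of a deformation to the normal cone (cf. \cite{RT}).

\begin{thm}[Addition]\label{addition}
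For $1\le i\le s$, let $Y_i$ be a smooth variety, $A_i$ a big Cartier divisor
on $Y_i$ with rational volume, and $G_i$ a nonzero effective Cartier divisor on
$Y_i$. Set
$$
I_i=\int_0^\infty v(A_i-tG_i)\,dt .
$$
Then $\sum r_iI_i\in\cV$ for all positive rational numbers $r_1,\ldots,r_s$.
\end{thm}

\begin{proof}
{\it Step 1.} Set $w_i=v(A_i)\in\Q_{>0}$. We construct a variety $X$ and a
Cartier divisor $L$ on it such that
\begin{equation}\label{sum}
v(L)=w_1\cdots w_s\sum_{i=1}^s\frac{I_i}{w_i}.
\end{equation}

Choose an integer $c>0$ such that no $A_i-cG_i$ is pseudoeffective. Let
$Y=\prod Y_i$ and $A=A_1\boxtimes\cdots\boxtimes A_s$. We keep the notation
$G_i$ for the pull back of $G_i$ to $Y$. Let $\tau$ be an affine coordinate on
$\bP^1$, and choose distinct numbers $\tau_1,\ldots,\tau_s\in\C$. Let $\fa_i$ be
the ideal sheaf of the subscheme $G_i\times\{\tau_i\}$ of $Y\times\bP^1$. These
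subschemes are disjoint. Let $\mu:X\to Y\times\bP^1$ be the blow-up of
$\fa=\prod\fa_i^c$, write $\fa\cO_X=\cO_X(-R)$, and set
$$
L=\mu^*\bigl(A\boxtimes\cO_{\bP^1}(sc)\bigr)-R .
$$

For $m\gg0$ we have $\mu_*\cO_X(-mR)=\fa^m$ \cite[5.4.24]{La}. Thus $H^0(X,mL)$
is the space of polynomials in $\tau$ of degree at most $smc$, with
coefficients in $H^0(Y,mA)$, which lie in $\fa_i^{mc}$ for all $i$. The $i$-th
condition says that, for each $j<mc$, the coefficient of $(\tau-\tau_i)^j$ in
the Taylor expansion at $\tau_i$ belongs to $H^0(Y,mA-(mc-j)G_i)$.

Choose a basis of $H^0(Y_i,mA_i)$ adapted to the filtration by the subspaces
$H^0(Y_i,mA_i-jG_i)$, $j\ge0$. For a basis element $e_i$, let $a(e_i)$ be the
largest $j$ such that $e_i$ lies in the $j$-th subspace. By the choice of $c$,
we have $a(e_i)<mc$. By the K\"unneth formula, the products
$e=e_1\otimes\cdots\otimes e_s$ form a basis of $H^0(Y,mA)$, and those with
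$a(e_i)\ge j$ form a basis of $H^0(Y,mA-jG_i)$.

It follows that $\sum_e f_e(\tau)e$ is a section of $mL$ if and only if each
polynomial $f_e$ has degree at most $smc$ and vanishes at each $\tau_i$ to order
at least $mc-a(e_i)$. For a given $e$, these polynomials form a space of
dimension
$$
smc+1-\sum_i(mc-a(e_i))=1+\sum_ia(e_i).
$$
Set $h_i=h^0(Y_i,mA_i)$. Summing over $e$, we find
$$
h^0(X,mL)=\prod_ih_i+\sum_i\Bigl(\prod_{k\ne i}h_k\Bigr)
\sum_{j=1}^{mc}h^0(Y_i,mA_i-jG_i).
$$
Let $n_i=\dim Y_i$. Then $h_i=w_im^{n_i}+o(m^{n_i})$, and by
Lemma~\ref{uniform} the inner sum is $I_im^{n_i+1}+o(m^{n_i+1})$. Since
$\dim X=1+\sum n_i$, we obtain (\ref{sum}).

{\it Step 2.} The set $\cV$ is stable under multiplication by $\Q_{>0}$.
Indeed, apply Step 1 with $s=1$, $Y_1=\bP^1$, $\deg A_1=1$ and $\deg G_1=k$.
We get a divisor $L_k$ on a surface with $v(L_k)=1/(2k)$. If $D$ is a Cartier
divisor on a variety of dimension $n$, then (\ref{product}) gives
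$$
\vol\bigl(D\boxtimes L_k\boxtimes\cO_{\bP^1}(d)\bigr)
=\frac{(n+3)!}{n!}\cdot\frac{d}{2k}\cdot\vol(D).
$$
The positive integers $d$ and $k$ are arbitrary, which proves the claim.

{\it Step 3.} Choose an integer $N>0$ such that all $Nr_iw_i$ are integers.
Apply Step 1 to the list in which the triple $(Y_i,A_i,G_i)$ is repeated
$Nr_iw_i$ times. The resulting volume is a positive rational multiple of
$\sum r_iI_i$, and we conclude by Step 2.
\end{proof}

\subsection{Cell integrals}

A {\em box} in $\R^r$ is a product of compact intervals of positive length with
rational end points.

\begin{defn}\label{cell}
A {\em cell integral} is a number of the form
$$
I=\int_B\int_0^\infty p(x)\prod_{j=1}^s(\lambda_j(x)-t)_+\,dt\,dx ,
$$
where
\begin{itemize}
\item[-] $B$ is a box;
\item[-] $s\ge1$, and $\lambda_1,\ldots,\lambda_s$ are concave quadrics, not
necessarily distinct, which are positive on $B$;
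\item[-] $p$ is a product of rational affine functions which are positive on $B$.
\end{itemize}
We denote by $\cT$ the set of finite nonempty sums of cell integrals.
\end{defn}

Constant factors are allowed in $p$, so $\cT$ is stable under multiplication by
$\Q_{>0}$. Taking $p$ and the $\lambda_j$ constant shows that $\Q_{>0}\subset\cT$.

\begin{prop}\label{T_in_V}
$\cT\subset\cV$.
\end{prop}

\begin{proof}
Let $I$ be a cell integral. After a rational affine change of variables we may
assume $B=[0,1]^r$. Apply Example~\ref{quadric} to each $\lambda_j$ and to each
affine factor of $p$. Let $Y$ be the product of the resulting abelian varieties,
and let $D(x)$ be the sum of the pull backs of the resulting classes. Let $G$ be
the sum of the pull backs of the divisors attached to the $\lambda_j$; the
factors of $p$ do not contribute to $G$. By (\ref{product}),
$$
v(D(x)-tG)=p(x)\prod_j(\lambda_j(x)-t)_+\qquad(x\in B).
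$$
Choose an integer $k>0$ such that the coefficients of $kD(x)$ are classes of
Cartier divisors. Let $f:X\to Y$ and $A$ be given by Lemma~\ref{bundle} for
$kD(x)$. With $n=\dim Y$, homogeneity gives
$$
v(A)=k^n\int_Bp\prod_j\lambda_j\,dx\in\Q_{>0},
\qquad
\int_0^\infty v(A-tf^*G)\,dt=k^{n+1}I .
$$
So every cell integral is a positive rational multiple of an integral of the
kind considered in Theorem~\ref{addition}. That theorem gives the result.
\end{proof}

\begin{lem}[Cutting Lemma]\label{cutting}
If $\theta\in\cT+\Q$ and $\theta>0$, then $\theta\in\cT$.
\end{lem}

\begin{proof}
We first show that a cell integral $I$ is congruent modulo $\Q$ to arbitrarily
small elements of $\cT$. In the notation of Definition~\ref{cell}, the function
$\lambda=\min_j\lambda_j$ is continuous and positive on $B$. Given $\epsilon>0$,
we can subdivide $B$ into finitely many boxes $B_\alpha$ and choose rational
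numbers $t_\alpha\ge0$ such that
$$
0<\lambda(x)-t_\alpha<\epsilon\qquad(x\in B_\alpha).
$$
On $B_\alpha\times[0,t_\alpha]$ the integrand is a polynomial with rational
coefficients, so its integral is rational. The integral over
$B_\alpha\times[t_\alpha,\infty)$ is the cell integral $I_\alpha$ attached to
$B_\alpha$, $p$ and the concave quadrics $\lambda_j-t_\alpha$. Hence
$I\equiv\sum I_\alpha$ modulo $\Q$, and
$$
\sum_\alpha I_\alpha\le\epsilon\int_Bp\prod_j\lambda_j\,dx .
$$
This proves the claim.

Applying it to each summand, we find $\theta'\in\cT$ with $\theta'<\theta$ and
$\theta-\theta'\in\Q$. Since $\Q_{>0}\subset\cT$, we get $\theta\in\cT$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Realizing periods}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The set $\cT+\Q$ contains $\Q$, and it is closed under addition and under
multiplication by $\Q_{>0}$. Therefore
$$
\cA=\{\theta\in\R;\ \theta\in\cT+\Q\text{ and }-\theta\in\cT+\Q\}
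$$
is a $\Q$-vector space containing $\Q$. By the Cutting Lemma and
Proposition~\ref{T_in_V}, its positive elements are volumes. We show in this
chapter that $\cA$ contains all real periods.

\subsection{Change of sign}

\begin{lem}\label{sign}
Let $\lambda_0,\ldots,\lambda_s$ be concave quadrics which are positive on a box
$B$. Set $u_j=\lambda_j(x)-t$ and
$$
K=\{(x,t);\ x\in B,\ 0\le t\le\min_j\lambda_j(x)\}.
$$
If $\varphi\in\Q[x,t]$ is divisible by $u_0^2\cdots u_s^2$, then
$\int_K\varphi\,dx\,dt\in\cA$.
\end{lem}

\begin{proof}
The products of rational affine functions positive on $B$ span $\Q[x]$, and
$\Q[x,t]=\Q[x,u_0]$. By linearity we may assume
$$
\varphi=p\,u_0^{k_0}\cdots u_s^{k_s},
$$
where $p$ is such a product and all $k_j\ge2$. Then $I=\int_K\varphi$ is a cell
integral, and it remains to prove that $-I\in\cT+\Q$.

The polynomial $W=u_0\varphi$ vanishes for $t=\min_j\lambda_j(x)$, and
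$$
-\partial_tW=(k_0+1)\varphi+\sum_{j=1}^sk_j\frac{W}{u_j}.
$$
Integrating over $K$ gives
$$
(k_0+1)I+\sum_{j=1}^sk_j\int_K\frac{W}{u_j}=\int_BW(x,0)\,dx\in\Q .
$$
Each $W/u_j$ is the product of $p$ and a monomial in $u_0,\ldots,u_s$ with all
exponents positive. So its integral over $K$ is a cell integral. Hence
$-I\in\cT+\Q$.
\end{proof}

\subsection{Integrals over semialgebraic sets}

\begin{defn}
A {\em basic set} is a bounded subset of $\R^r$ of the form
$$
\Omega=\{x;\ f_1(x)>0,\ldots,f_s(x)>0\},\qquad f_i\in\Q[x].
$$
\end{defn}

Our constructions give integrands which vanish on the boundary of $\Omega$. The
following theorem shows that nothing is lost in this way. It was applied to
periods by P. Belkale and P. Brosnan \cite{BB}.

\begin{thm}\label{bernstein} (J. Bernstein \cite{Be}, M. Kashiwara \cite{Ka})
Let $F\in\C[x]$ be nonconstant. There exist a differential operator
$P(\sigma)$ in $x$, with coefficients in $\C[x,\sigma]$, and a monic polynomial
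$b(\sigma)$ whose roots are negative rational numbers, such that
$$
P(\sigma)F^{\sigma+1}=b(\sigma)F^\sigma .
$$
\end{thm}

If $F\in\Q[x]$, this identity is a system of linear equations over $\Q$ for the
coefficients of $P$. We may then take $P$ with coefficients in $\Q[x,\sigma]$.

\begin{lem}\label{weight}
Let $\Omega=\{f_1>0,\ldots,f_s>0\}$ be a basic set and $F=f_1\cdots f_s$. For
every $p\in\Q[x]$ and every integer $N\ge1$ there exists $p'\in\Q[x]$ such that
$$
\int_\Omega p\,dx=\int_\Omega F^Np'\,dx .
$$
\end{lem}

\begin{proof}
We may assume $\Omega\ne\emptyset$, so that $F$ is nonconstant. The polynomial
$H=F^N$ is positive on $\Omega$ and vanishes on its boundary. Let $P$ and $b$ be
given by Theorem~\ref{bernstein} for $H$, with rational coefficients, and let
$P(\sigma)^*$ be the formal adjoint of $P(\sigma)$.

For real $\sigma\gg0$, the function equal to $H^{\sigma+1}$ on $\Omega$ and to
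$0$ elsewhere has compact support and continuous derivatives up to the order of
$P$. Integration by parts gives
$$
b(\sigma)\int_\Omega H^\sigma p\,dx=\int_\Omega H^{\sigma+1}P(\sigma)^*p\,dx .
$$
Both sides are holomorphic for $\operatorname{Re}\sigma>0$, so the equality
holds for all $\sigma>0$. By dominated convergence it holds for $\sigma=0$.
Since $b(0)$ is a nonzero rational number, we can take $p'=P(0)^*p/b(0)$.
\end{proof}

\begin{prop}\label{basic}
If $\Omega$ is a basic set and $p\in\Q[x]$, then $\int_\Omega p\,dx\in\cA$.
\end{prop}

\begin{proof}
Let $\Omega=\{f_1>0,\ldots,f_s>0\}$ and $d=\max_i\deg f_i$.

{\it Step 1.} Assume $d\le2$. Let $B$ be a box containing $\Omega$. Choose a
large integer $C$, and then a large integer $C'$, such that
$$
\lambda_0=C'-C\sum_i x_i^2,\qquad \lambda_j=\lambda_0+f_j\quad(1\le j\le s)
$$
are concave quadrics, positive on $B$. We use the notation of
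Lemma~\ref{sign}, with $u=u_0$ as a coordinate in place of $t$. Then
$u_j=u+f_j$ for $j\ge1$, and
$$
K=\{(x,u);\ x\in B,\ \beta(x)\le u\le\lambda_0(x)\},
\qquad \beta=\max(0,-f_1,\ldots,-f_s).
$$
Define
$$
F=\prod_{j=1}^sf_j,\qquad g=\prod_{j=1}^s(u+f_j)^3,\qquad
\Phi=F^9-(F^3-g)^3 .
$$
Since $u$ divides $F^3-g$ and $\prod_j(u+f_j)^2$ divides $\partial_ug$, the
polynomial
$$
\partial_u\Phi=3(F^3-g)^2\,\partial_ug
$$
is divisible by $u_0^2\cdots u_s^2$.

If $x\in\Omega$, then $\beta(x)=0$ and $\Phi(x,\beta(x))=F(x)^9$. If
$x\in B\setminus\Omega$, then $\beta(x)=-f_j(x)$ for some $j$, so $g$ and $\Phi$
vanish at $(x,\beta(x))$. Therefore, for every $p'\in\Q[x]$,
$$
\int_Kp'\,\partial_u\Phi\,dx\,du
=\int_Bp'(x)\,\Phi(x,\lambda_0(x))\,dx-\int_\Omega F^9p'\,dx .
$$
The left hand side is in $\cA$ by Lemma~\ref{sign}, and the first term on the
right is rational. Hence $\int_\Omega F^9p'\in\cA$ for all $p'$, and we conclude
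by Lemma~\ref{weight}.

{\it Step 2.} Assume $d\ge3$. Let $e$ be the total number of terms of degree
$d$ in $f_1,\ldots,f_s$. We use lexicographic induction on $(d,e)$, with the
number of variables arbitrary.

A rational translation does not change $(d,e)$, so we may assume that all
coordinates are greater than $1$ on $\Omega$. We add the polynomials $x_i-1$ to
the list of the $f_j$. This changes neither $\Omega$ nor $(d,e)$. Suppose that
$f_1$ has degree $d$, and separate one of its terms of degree $d$:
$$
f_1=f+c\,x_ix_j\,\nu .
$$
Here $c\in\Q\setminus\{0\}$, the monomial $\nu$ has degree $d-2$, and $i=j$ is
allowed. With a new variable $y$, set
$$
\Omega'=\{(x,y);\ f+c\,y\,\nu>0,\ \ c(x_ix_j-y)>0,\ \ f_2>0,\ldots,f_s>0\}.
$$
The inequalities $f_2,\ldots,f_s>0$ imply $\nu\ge1$. In terms of
$z=c(x_ix_j-y)$, the first two inequalities then read
$$
0<z<f_1/\nu .
$$
Thus $\Omega'$ is bounded, it projects onto $\Omega$, and its fibers are
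intervals of length $f_1/(|c|\nu)$. For every $p'\in\Q[x]$ we obtain
$$
\int_\Omega f_1p'\,dx=\int_{\Omega'}|c|\,\nu\,p'\,dx\,dy .
$$
The polynomials defining $\Omega'$ have degree at most $d$, and they have $e-1$
terms of degree $d$ in total. By induction, or by Step 1, the right hand side is
in $\cA$. Since $f_1$ divides $f_1\cdots f_s$, Lemma~\ref{weight} gives
$\int_\Omega p\in\cA$.
\end{proof}

\subsection{The main theorem}

We need one fact about periods, in order to remove poles and unbounded domains.

\begin{thm}\label{reduction} (J. Viu-Sos \cite{Vi}; cf. M. Yoshinaga \cite{Yo})
Every positive real period is the Lebesgue measure of a compact subset of some
$\R^r$ which is semialgebraic over the field of real algebraic numbers.
\end{thm}

\begin{thm}\label{main_thm}
For every real period $\theta\ge0$ there exist a smooth variety $X$ and a
Cartier divisor $D$ on $X$ such that $\vol(D)=\theta$.
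\end{thm}

\begin{proof}
The zero divisor has volume $0$, so assume $\theta>0$. Let $S\subset\R^r$ be a
set of measure $\theta$ as in Theorem~\ref{reduction}. Real algebraic numbers
are definable in the ordered field $\R$ without parameters. So, by the
Tarski--Seidenberg theorem, $S$ is a Boolean combination of sign conditions on
nonzero polynomials $f_1,\ldots,f_s\in\Q[x]$. Outside the null set
$\{f_1\cdots f_s=0\}$, it is a finite disjoint union of sets of the form
$$
\{\pm f_1>0,\ldots,\pm f_s>0\}.
$$
These are contained in $S$, so they are basic sets. Proposition~\ref{basic},
with $p=1$, shows that $\theta\in\cA\subset\cT+\Q$. By the Cutting Lemma
$\theta\in\cT$, and by Proposition~\ref{T_in_V} we have $\theta\in\cV$. A
resolution of singularities makes the variety smooth.
\end{proof}

\begin{cor}
An algebraic number is the volume of a Cartier divisor if and only if it is
real and nonnegative.
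\end{cor}

\begin{rem}
The corollary does not depend on Theorem~\ref{reduction}, since for algebraic
$\theta$ we can take $S=[0,\theta]$. The dimension of the variety that we
construct depends on $\theta$, and we have not tried to minimize it.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A volume involving $e^{2\pi}$}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The volume function (\ref{det}) is semialgebraic, and for this reason its
integrals over boxes are periods. We now apply Lemma~\ref{bundle} to a volume
function with infinitely many polynomial pieces.

\subsection{The blow-up of $E\times E$}

Let $\mu:Y\to E\times E$ be the blow-up of the origin, with exceptional curve
$R$. The role of the elliptic curves through the origin in the geometry of $Y$
is known from the computation of Seshadri constants in \cite{BS}. For
$(w,b,a)\in\R^3$ set
$$
D(w,b,a)=\mu^*\Theta\begin{pmatrix}w&b\\ b&a\end{pmatrix}-wR,
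\qquad V(w,b,a)=\vol(D(w,b,a)).
$$
For $n\in\Z$, let $\Sigma_n\subset\R^3$ be the cone of vectors
\begin{equation}\label{cone}
(w,b,a)=x\,(1,n,n^2)+y\,(1,n+1,(n+1)^2)+z\,(0,0,1)
\end{equation}
with $x,y,z\ge0$. These cones have disjoint interiors, and the substitution
(\ref{cone}) has determinant $1$.

\begin{lem}\label{chambers}
Set $h(x,z)=z^2-((z-x)_+)^2$. Then $V=h(x,z)+h(y,z)$ on $\Sigma_n$, and $V=0$
outside $\bigcup_n\Sigma_n$.
\end{lem}

\begin{proof}
Let $C_n$ and $\Gamma$ be the proper transforms of the elliptic curves
$\{z_1+nz_2=0\}$ and $\{z_2=0\}$. The classes of these elliptic curves
correspond to the vectors $(1,n,n^2)$ and $(0,0,1)$. The curves $C_n$,
$C_{n+1}$, $\Gamma$ are pairwise disjoint. Each has self-intersection $-1$ and
intersection number $1$ with $R$. Since $w=x+y$ in (\ref{cone}), we have
\begin{equation}\label{class}
D(w,b,a)\equiv xC_n+yC_{n+1}+z(\Gamma+R).
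\end{equation}

Assume $x,y,z\ge0$. Set $x'=\min(x,z)$, $y'=\min(y,z)$ and
$$
P=x'C_n+y'C_{n+1}+z(\Gamma+R),\qquad N=(x-x')C_n+(y-y')C_{n+1}.
$$
Then
$$
P\cdot C_n=z-x',\quad P\cdot C_{n+1}=z-y',\quad P\cdot\Gamma=0,\quad
P\cdot R=x'+y'.
$$
So the effective divisor $P$ is nef and orthogonal to the components of $N$,
whose intersection matrix is negative definite. Hence $P+N$ is the Zariski
decomposition, and
$$
V=P^2=(2zx'-x'^2)+(2zy'-y'^2)=h(x,z)+h(y,z).
$$

If $w\le0$, the push forward of $D(w,b,a)$ to $E\times E$ is not big, so $V=0$.
If $w>0$, the vector $(w,b,a)$ has the form (\ref{cone}) for some $n$, with
$x,y\ge0$ and $z\in\R$. When $z<0$, formula (\ref{class}) shows that
$V\le\vol(xC_n+yC_{n+1})=0$.
\end{proof}

\subsection{The fourfold}

\begin{thm}\label{coth_thm}
There exist a smooth fourfold $X$ and a Cartier divisor $A$ on $X$ such that
$$
\vol(A)=\frac65\,\pi\coth\pi .
$$
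\end{thm}

\begin{proof}
Apply Lemma~\ref{bundle} to the family $D(2x_1,2x_2-1,2-2x_1)$, whose
coefficients are classes of Cartier divisors on $Y$. We obtain a Cartier divisor
$A$ on a $(\bP^1)^2$-bundle $X$ over $Y$, with
$$
\vol(A)=\frac{4!}{2!}\int_{[0,1]^2}V(2x_1,2x_2-1,2-2x_1)\,dx .
$$
The function $V$ is homogeneous of degree $2$. It vanishes unless $w>0$ and
$wa>b^2$, so $V(w,b,1-w)=0$ unless $0<w<1$ and $|b|<\frac12$. Therefore
$$
\vol(A)=48J,\qquad J=\int_{\R^2}V(w,b,1-w)\,dw\,db .
$$

We compute $J$ by a Laplace transform. Slicing by the planes $w+a=s$ gives
$$
\int_{\R^3}Ve^{-w-a}\,dw\,db\,da=J\int_0^\infty s^4e^{-s}\,ds=24J .
$$
Set $\rho_n=n^2+1$. On $\Sigma_n$ we have $w+a=\rho_nx+\rho_{n+1}y+z$. For
$\rho>0$,
$$
\int_0^\infty\!\!\int_0^\infty h(x,z)e^{-\rho x-z}\,dx\,dz
=\frac2\rho-\frac2{\rho+1}=\frac{2}{\rho(\rho+1)} .
$$
By Lemma~\ref{chambers} and the identity $\rho_{n-1}+\rho_{n+1}=2(\rho_n+1)$,
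$$
24J=\sum_{n\in\Z}\frac{2}{\rho_n(\rho_n+1)}
\Bigl(\frac1{\rho_{n+1}}+\frac1{\rho_{n-1}}\Bigr)
=4\sum_{n\in\Z}\frac1{\rho_{n-1}\rho_n\rho_{n+1}} .
$$
We have the partial fraction decomposition
$$
\frac5{\rho_{n-1}\rho_n\rho_{n+1}}
=\frac1{\rho_n}-\frac18\Bigl(\frac1{\rho_{n+1}}+\frac1{\rho_{n-1}}\Bigr)
+\frac38\Bigl(\frac{n+1}{\rho_{n+1}}-\frac{n-1}{\rho_{n-1}}\Bigr).
$$
The last term telescopes to $0$ when summed over $\Z$, and
$\sum_{n\in\Z}1/\rho_n=\pi\coth\pi$. Hence
$$
24J=4\cdot\frac15\cdot\frac34\,\pi\coth\pi=\frac35\,\pi\coth\pi ,
$$
and the theorem follows.
\end{proof}

\begin{cor}
Either some volume on a smooth fourfold is not a period, or $e^{2\pi}$ is a
quotient of two periods.
\end{cor}

\begin{proof}
The periods form a $\Q$-algebra containing $\pi$. If the volume in
Theorem~\ref{coth_thm} is a period, then so is $\theta=\pi\coth\pi$, and
$e^{2\pi}=(\theta+\pi)/(\theta-\pi)$.
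\end{proof}

\addcontentsline{toc}{section}{\bf References}

\end{document}
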